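\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newenvironment{proof}{\noindent\textit{Proof}:}{\hfill$\square$\par\medskip}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bE}{\bar E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pt}[1]{\par\medskip\noindent\textbf{#1}\ }

\title{\textbf{The Kac-Luttinger Conjecture\\ for General Poisson Impurities}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove the \textit{Kac-Luttinger conjecture} for the perfect Bose gas in every dimension, for soft or hard Poisson impurities of any strength and concentration, and in the \textit{almost sure} sense. Above the critical density the whole condensate occupies the ground state, which is localized in a single ball of logarithmic volume. We find the sharp exponent for the spacing of the box sizes along which this holds almost surely. We also show that the rescaled lowest energy levels converge to a \textit{Poisson process}. In particular, the spectral gap in a box $\Lambda$ has the exact order $(\ln|\Lambda|)^{-1-2/d}$ predicted by Sznitman, with an explicit exponential limit law.
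\end{abstract}

\noindent\textbf{Keywords:} Bose-Einstein condensation, Poisson potential, Lifshitz tail, spectral gap

\section{Introduction}

\textbf{1.1} A perfect Bose gas among repulsive Poisson impurities has a finite critical density $\rho_c$ in every dimension, because of the \textit{Lifshitz tail} of the density of states. Above $\rho_c$ it undergoes \textit{generalized} Bose-Einstein condensation (BEC) \cite{LPZ}. Kac and Luttinger \cite{KL} conjectured that the condensate occupies the ground state alone.

Lenoble and Zagrebnov \cite{LZ} treated the \textit{Luttinger-Sy model}, in which $d=1$ and the impurities are impenetrable points. They obtained the conjecture along independent samples of intervals, and they identified the \textit{off-diagonal long-range order} (ODLRO) with the condensate density. See also \cite{JPZ}. Kerner, Pechmann and Spitzer \cite{KPS2} reduced the conjecture to a bound on the spectral gap, and verified this bound in probability for the same model. For penetrable impurities in $d=1$ there are partial results \cite{KPS1,P}. To reach probability close to one, they require either a large strength or a large number of admitted condensate states.

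For $d\ge2$ the best result is due to Sznitman \cite{S2}; see \cite{BKPS} for a recent account. For \textit{hard balls} he proved that the gap in a cube $\Lambda$ is at least of order $(\ln|\Lambda|)^{-1-2/d}$ \textit{in probability}, and he deduced the conjecture in the same sense. He predicted that this order is exact, and noted that his key estimate depends on the obstacles being hard balls. To our knowledge three questions have remained open: the conjecture for soft impurities (even for $d=1$), its almost sure version beyond the Luttinger-Sy model, and the true size of the gap for $d\ge2$.

\pt{1.2} This paper answers all three. We allow any $d\ge1$ and any concentration $\nu>0$. An impurity may be any bounded repulsive potential of compact support, a hard core of any Lipschitz shape, a sum of the two, or, for $d=1$, a point potential of finite or infinite amplitude.

Put $N$ particles in the cube $\Lambda$ of volume $N/\rho$, centred at the origin of one fixed realization of the impurities. We prove that \textit{almost surely}, as $N\to\infty$, the density of particles in the ground state tends to $(\rho-\rho_c)_+$ and the other states carry no condensate (Theorem \ref{th:bec}). The same holds along any sides $L_k$ with $L_{k+1}-L_k\ge cL_k^{-\theta}$ for some $\theta<d$. It fails for spacing $L_k^{-d}$ (Theorem \ref{th:sharp}).

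We also determine the joint limit law of the lowest eigenvalues (Theorem \ref{th:poisson}). For the gap it gives
\begin{equation}\label{gaplaw}
\lim_{|\Lambda|\to\infty}\PP\Big\{E_2(\Lambda)-E_1(\Lambda)>\frac{2\kappa\,\nu^{2/d}\,x}{d\,(\ln|\Lambda|)^{1+2/d}}\Big\}=e^{-x},\qquad x\ge0,
\end{equation}
where $\kappa$ is the lowest Dirichlet eigenvalue of $-\Delta$ in a ball of unit volume. This law does not depend on the impurity. Limit theorems for extreme levels were known for one-dimensional point potentials \cite{GMS,KQ}, and for lattice potentials with, for instance, doubly exponential tails \cite{BK}.

The idea of dilating the impurity cloud is Sznitman's \cite{S2}. We add two facts to it. First, a low-lying state has so little energy near the impurities that a dilation by $e^s$ multiplies its energy by $e^{-2s+o(s)}$, for every type of impurity and both signs of $s$. Second, the probabilistic cost of a dilation can be computed asymptotically from the dependence of the Lifshitz tail on $\nu$. The preparatory sections adapt known methods: coarse graining as in \cite{DV,S1}, and reduction to independent boxes as in \cite{BK,S2}. The passage from the gap to BEC follows the idea of \cite{KPS2}. For hard obstacles the nearly spherical shape of the relevant region is known \cite{DX,S2}.

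\pt{1.3} Section 2 defines the model and gives a Lifshitz estimate with an error term. Section 3 localizes the low-lying states. Section 4 contains the dilation argument, which we apply to the lowest levels in Section 5. BEC and ODLRO are proved in Section 6. Section 7 treats sharpness and the canonical ensemble.

\section{The Model and its Lifshitz Tail}

\textbf{2.1} Let $\omega\subset\RR^d$ be a Poisson point set of intensity $\nu>0$, with law $\PP=\PP_\nu$. The single-impurity potential $u$ is of one of two kinds.
\begin{itemize}
\item[(I)] $u=w+\infty\cdot\mathbb I_K$. Here $w\ge0$ is bounded, measurable and compactly supported, $K$ is empty or the closure of a bounded Lipschitz open set, and $u$ is not a.e.\ zero.
\item[(II)] $d=1$ and $u=a\delta$ with $0<a\le\infty$.
\end{itemize}
We choose the unit of length so that $u$ is supported in the ball $B(0,1)$. For a bounded open set $U$ the one-particle Hamiltonian is defined by the form
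\[
q(f)=\|\nabla f\|^2+p(f),\qquad p(f)=\sum_{x\in\omega}\int w(y-x)f(y)^2dy,\qquad f\in H^1_0(U\setminus(\omega+K)).
\]
In case (II) we take $K=\emptyset$ and $p(f)=a\sum_{x\in\omega}f(x)^2$ if $a<\infty$. We take $K=\{0\}$ and $p=0$ if $a=\infty$, which is the Luttinger-Sy model. Functions are real and extended by zero.

The eigenvalues are $E_1(U)\le E_2(U)\le\dots$, written $E_j^\omega(U)$ when needed, and equal to $+\infty$ if the form domain is trivial. They increase when $U$ shrinks or points are added, and depend only on the points within distance $1$ of $U$. For eigenfunctions $\varphi,\varphi'$ with eigenvalues $E,E'$, and a Lipschitz function $\zeta$,
\begin{equation}\label{ims}
q(\zeta\varphi,\zeta\varphi')=\tfrac12(E+E')\langle\zeta\varphi,\zeta\varphi'\rangle+\int|\nabla\zeta|^2\varphi\varphi'.
\end{equation}
A ground state can be chosen non-negative. It then satisfies $-\Delta\varphi\le E_1\varphi$ in distributions on all of $\RR^d$: test the equation with $\zeta\min(\varphi/\epsilon,1)$, $\zeta\ge0$, and let $\epsilon\downarrow0$.

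Cubes are open and parallel to the axes, $\Lambda_L=(-L/2,L/2)^d$, and $A^t$ is the open $t$-neighbourhood of $A$. Comparison with the free Laplacian gives
\begin{equation}\label{weyl}
\#\{j:E_j(\Lambda_L)\le E\}\le C|\Lambda_L|E^{d/2}.
\end{equation}
Constants $c,C>0$ may depend on the fixed parameters and change from line to line.

\pt{2.2} For $b\ge1$ divide $\RR^d$ into the cells $b(i+[0,1)^d)$, $i\in\mathbb Z^d$. Let $S_b$ be the union of the \textit{empty} cells, those containing no point of $\omega$.

\begin{lemma}\label{l:empty}
Every $f$ in the form domain satisfies $\int_{\RR^d\setminus S_b}f^2\le Cb^{d+2}q(f)$.
\end{lemma}
\begin{proof}
Let a cell $Q$ contain $x\in\omega$, and let $Q^*$ be the concentric cube of side $3b$. Write $\bar f$ for the mean of $f$ over $Q^*$, and put $T=\int_{Q^*}|\nabla f|^2$. The Poincar\'e inequality gives $\int_{Q^*}(f-\bar f)^2\le Cb^2T$. If $p_x$ is the term of $p$ belonging to $x$, then
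\[
\bar f^{\,2}\le C(b^2T+p_x(f)).
\]
In case (I) this follows by integrating $\bar f^{\,2}\le2f^2+2(f-\bar f)^2$ over $x+K$ or against $w(\cdot-x)$. In case (II) it follows from $\bar f^{\,2}\le2f(x)^2+6bT$. Hence $\int_Qf^2\le Cb^{d+2}(T+p_x(f))$. Now sum over $Q$.
\end{proof}

Let $v(E)=(\kappa/E)^{d/2}$ be the volume of a ball with lowest Dirichlet eigenvalue $E$. The Faber-Krahn inequality states that $\|\nabla g\|^2\ge\kappa|\{g\ne0\}|^{-2/d}\|g\|^2$ for $g\in H^1(\RR^d)$.

\begin{lemma}\label{l:fk}
Let $j\in\{1,2\}$ and let $f_1,\dots,f_j\in H^1(\RR^d)$ be normalized, with $f_1f_2=0$ if $j=2$. If $\|\nabla f_i\|^2\le E$ and $\int_{\RR^d\setminus S}f_i^2\le\epsilon^3$ for each $i$, then $|S|\ge j(1-C\epsilon)v(E)$.
\end{lemma}
\begin{proof}
We may assume that $\epsilon$ is small and $|S|\le2v$, where $v=v(E)$. Put $\tau=\epsilon v^{-1/2}$ and $g_i=(|f_i|-\tau)_+$. Then $\||f_i|-g_i\|^2\le\tau^2|S|+\epsilon^3\le4\epsilon^2$. By the Faber-Krahn inequality, $|\{g_i>0\}|\ge(1-2\epsilon)^dv$. These sets are disjoint, and each has volume at most $\epsilon^3/\tau^2=\epsilon v$ outside $S$.
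\end{proof}

\pt{2.3} From now on $n$ is a large real parameter, which will play the role of $\ln|\Lambda|$. All estimates are meant for $n$ large enough. Set
\[
\bE=\kappa(\nu/n)^{2/d},\qquad R=n^{1/d},\qquad b=R^{1/(d+2)},\qquad\sigma=\frac1{4d},
\]
so that $\nu v(\bE)=n$. Let $S(U)$ be the union of the empty $b$-cells meeting $U$. By Lemma \ref{l:empty}, for $f$ in the form domain of $U$,
\begin{equation}\label{leak}
q(f)\le2\bE\quad\Longrightarrow\quad\int_{\RR^d\setminus S(U)}f^2\le C/R.
\end{equation}
If $E_2(U)\le E$, there are two disjointly supported normalized functions with $q\le E$. Indeed, if one of the first two eigenfunctions changes sign, we use its positive and negative parts. Otherwise the two are disjointly supported, by orthogonality. So Lemma \ref{l:fk} gives, for $j=1,2$,
\begin{equation}\label{vol}
E_j(U)\le E\le2\bE\quad\Longrightarrow\quad|S(U)|\ge j(1-n^{-\sigma})v(E).
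\end{equation}

\begin{proposition}\label{p:lif}
Uniformly in cubes $U$ of side at most $n^4$, in $E\in[\bE/2,2\bE]$, $\nu'\in[\nu/2,2\nu]$ and $y>0$,
\begin{align}
\ln\PP_{\nu'}\{|S(U)|\ge y\}&\le-\nu'y(1-n^{-\sigma}),\label{Stail}\\
\ln\PP_{\nu'}\{E_j(U)\le E\}&\le-j\nu'v(E)+O(n^{1-\sigma}),\qquad j=1,2.\label{lif}
\end{align}
If $j=1$ and the side of $U$ is at least $R\ln n$, then \eqref{lif} holds with equality.
\end{proposition}
\begin{proof}
At most $Cn^{4d}$ cells meet $U$. The probability that at least $k=\lceil y/b^d\rceil$ of them are empty is at most $(Cn^{4d}e^{-\nu'b^d})^k$. Since $b^d=n^{1/(d+2)}$ and $1/(d+2)>\sigma$, this gives \eqref{Stail}. Then \eqref{vol} gives \eqref{lif}. For the lower bound, fix a ball of volume $v(E)$ in $U$ and require that its $1$-neighbourhood, of volume $v(E)(1+O(1/R))$, contain no point.
\end{proof}

\section{Localization of Low-Lying States}

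\textbf{3.1} Fix $\eta\in(0,1/20]$, and then $\gamma>0$ with $(1+3\gamma)^{-d/2}>1-\eta$. Let $\LL=r_0\mathbb Z^d$ and $T_z=z+(-r_0,r_0)^d$ for $z\in\LL$. Here $r_0$ is a constant multiple of $R$, so large that there are $\chi_z\in C_0^\infty(T_z)$ with $\sum\chi_z^2=1$ and $\sum|\nabla\chi_z|^2\le\gamma\bE$.

Call $z\in\LL$ a \textit{well} if $E_1(T_z)\le(1+3\gamma)\bE$. By \eqref{lif},
\begin{equation}\label{well}
\PP\{z\text{ is a well}\}\le e^{-(1-\eta)n}.
\end{equation}
For lattice points with $|z-z'|_\infty>2r_0$ these events are independent. Let $Z(U)$ be the union of those $T_z$ which meet $U$ and for which $z$ is a well.

\begin{lemma}\label{l:agmon}
Let $U$ be bounded and open, and let $E_j(U)\le(1+\gamma)\bE$. Then $Z=Z(U)$ is non-empty, and the normalized eigenfunction satisfies $\int e^{c\dist(y,Z)/R}\varphi_j(y)^2dy\le C$. If $t\ge R$ and $U'$ is open with $U\cap Z^t\subset U'\subset U$, then
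\[
0\le E_j(U')-E_j(U)\le Cje^{-ct/R},
\]
provided the right side is at most $1$.
\end{lemma}
\begin{proof}
The IMS formula $q(f)=\sum_zq(\chi_zf)-\sum_z\int|\nabla\chi_z|^2f^2$ gives
\[
q(f)\ge(1+2\gamma)\bE\|f\|^2-(1+3\gamma)\bE\int_Zf^2.
\]
Thus $Z\ne\emptyset$. Take $f=e^{\alpha\dist(\cdot,Z)}\varphi_j$ with $\alpha^2=\gamma\bE/2$. By \eqref{ims}, $q(f)\le(1+3\gamma/2)\bE\|f\|^2$, whence $\|f\|^2\le2(1+3\gamma)/\gamma$.

Next let $\zeta=\min(1,(2-2\dist(\cdot,Z)/t)_+)$. The functions $\zeta\varphi_i$, $i\le j$, lie in the form domain of $U'$. By the decay just proved and \eqref{ims}, their Gram and energy matrices have entries $\delta_{ik}+O(e^{-ct/R})$ and $E_i(U)\delta_{ik}+O(e^{-ct/R})$. Apply the mini-max principle.
\end{proof}

\pt{3.2} Let $\Lambda(y)$ be the centred cube of volume $e^y$. Let $B_z$ and $B'_z$ be the cubes of sides $n^4$ and $n^4/2$ centred at $z$. Denote by $\Omega_n$ the event that
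\begin{itemize}
\item any two wells in $\Lambda(6n/5)$ satisfy $|z-z'|_\infty\le2r_0$ or $|z-z'|_\infty\ge n^5$;
\item $E_2(B_z)>(1+3\gamma)\bE$ for all $z\in\LL\cap\Lambda(6n/5)$.
\end{itemize}
By \eqref{well} and \eqref{lif},
\begin{equation}\label{omega}
1-\PP(\Omega_n)\le e^{6n/5-2(1-\eta)n+o(n)}\le e^{-n/2}.
\end{equation}
On $\Omega_n$ these wells form clusters of sup-norm diameter at most $2r_0$. Let $\cZ$ consist of one well from each cluster. The cubes $B_z$, $z\in\cZ$, are disjoint, and each has at most one eigenvalue below $(1+3\gamma)\bE$.

For $\Lambda=\Lambda_L\subset\Lambda(11n/10)$, let $Y_1(\Lambda)\le Y_2(\Lambda)\le\dots$ be the numbers $E_1(B_z\cap\Lambda)$, $z\in\cZ$, followed by $+\infty$. Apply Lemma \ref{l:agmon} with $t=n^3$ and $U'=\bigcup_{z\in\cZ}B_z\cap\Lambda$, bounding $j$ by \eqref{weyl}. On $\Omega_n$ we get
\begin{equation}\label{red}
E_j(\Lambda)\le(1+\gamma)\bE\quad\Longrightarrow\quad E_j(\Lambda)\le Y_j(\Lambda)\le E_j(\Lambda)+e^{-n^{3/2}}.
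\end{equation}
The inequality $E_j\le Y_j$ needs no restriction on the energy. Moreover, if $z\in\cZ$ and $B_z$ meets $\Lambda$, then $Z(B_z)\subset z+(-3r_0,3r_0)^d$. For such $z$,
\begin{equation}\label{half}
E_1(B_z)\le(1+\gamma)\bE\quad\Longrightarrow\quad E_1(B_z)\le E_1(B_z')\le E_1(B_z)+e^{-n^{3/2}}.
\end{equation}

\section{Dilation of the Impurity Cloud}

\textbf{4.1} The map $\omega\mapsto e^s\omega$ moves the impurities without changing their size, so it is not an exact scaling. For hard cores we control the discrepancy by the following lemma, which uses a domain variation in the spirit of \cite{Sa}.

\begin{lemma}\label{l:shell}
Let $K\subset B(0,1)$ be the closure of a Lipschitz open set. Let $0\le\varphi\in H^1(\RR^d)$ vanish on $K$ and satisfy $-\Delta\varphi\le\varphi$. Then for $0<t\le t_K$,
\[
\int_{K^t}\varphi^2\le C_K\,t^3\Big(\int_{B(0,4)}\varphi\Big)^2.
\]
\end{lemma}
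\begin{proof}
The function $\varphi(y)\cosh y_{d+1}$ is subharmonic in $\RR^{d+1}$. Hence $M:=\sup_{B(0,3)}\varphi\le C\int_{B(0,4)}\varphi$. Let $h$ minimize $J(g)=\int_{B(0,3)}(|\nabla g|^2-2g)$ among functions equal to $0$ on $K$ and to $1$ on $\partial B(0,3)$. Then $-\Delta h=1$ off $K$, so $\varphi\le Mh$ by the maximum principle. Every competitor satisfies $J(g)-J(h)=\|\nabla(g-h)\|^2$.

Gluing the graph directions of $\partial K$ by a partition of unity gives a smooth vector field, supported in $B(0,2)$, which points outward and is uniformly transversal to $\partial K$. Its flow $\Theta$ at time $Ct$ satisfies $\Theta(K)\supset K^t$ and $\nabla\Theta=\mathrm{Id}+O(t)$. The competitor $g=h\circ\Theta^{-1}$ vanishes on $K^t$, and $J(g)\le J(h)+Ct$ by a change of variables. Therefore $\int_{K^t}|\nabla h|^2\le Ct$ for all small $t$. The Poincar\'e inequality in the graph directions gives $\int_{K^t}h^2\le Ct^2\int_{K^{Ct}}|\nabla h|^2\le Ct^3$.
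\end{proof}

Put $m=\ln^2n$. A cube $U$ of side at most $n^4$ is called \textit{regular} if $|S(U)|\le(1+n^{-\sigma/2})n/\nu$ and no ball of radius $10$ meeting $U$ contains more than $m$ points. Subcubes of a regular cube are regular. By \eqref{vol}, a regular cube has $E_1(U)\ge\bE/2$.

Failure of the second condition is an increasing event of probability at most $n^{4d}C^m/\lfloor m\rfloor!\le e^{-m}$. The event $\{E_1(U)\le E\}$ is decreasing. Such events are negatively correlated, by the Harris inequality \cite[Theorem 20.4]{LP}. With \eqref{Stail} this gives
\begin{equation}\label{irreg}
\PP\{E_1(U)\le E,\ U\text{ not regular}\}\le e^{-n-n^{1-\sigma/2}/2}+e^{-m}\,\PP\{E_1(U)\le E\}.
\end{equation}

\begin{proposition}\label{p:dil}
Let $U$ be regular for $\omega$, and let $E=E_1^\omega(U)\le(1+n^{-\sigma/2})\bE$. Then
\[
E_1^{e^s\omega}(e^sU)\le E\exp\big(-2s+|s|n^{-\sigma/5}\big)\qquad\text{for all }|s|\le n^{-1/2}.
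\]
\end{proposition}
\begin{proof}
\textit{Step 1: little energy lies near the impurities.} Let $\varphi\ge0$ be a normalized ground state. Put $\psi=\varphi*k$, where $k$ is the uniform probability density on $B(0,5)$. Its characteristic function satisfies
\[
(1-\hat k(\xi))^2\le C|\xi|^2(1-\hat k(\xi)^2).
\]
Indeed, both sides are of order $|\xi|^4$ near $0$, and $|\hat k|$ stays away from $1$ elsewhere. Hence
\begin{equation}\label{moll}
\|\psi-\varphi\|^2\le C(\|\nabla\varphi\|^2-\|\nabla\psi\|^2)\le CR^{-2}.
\end{equation}
So $\|\psi\|\ge1-C/R$, and $\int_{\RR^d\setminus S(U)}\psi^2\le C/R$ by \eqref{leak}. Lemma \ref{l:fk} for $\psi/\|\psi\|$ and the bound on $|S(U)|$ give $\|\nabla\psi\|^2\ge(1-Cn^{-\sigma/2})\bE$. Since $\|\nabla\varphi\|^2+p(\varphi)=E$, the first inequality in \eqref{moll} now yields
\begin{equation}\label{small}
p(\varphi)+\|\psi-\varphi\|^2\le Cn^{-\sigma/2}E.
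\end{equation}

\textit{Step 2: hard cores.} In case (II), or if $K=\emptyset$, put $f=\varphi$. Otherwise let $t=3|s|>0$ and $f=\zeta\varphi$, where $\zeta=\min(1,(\dist(\cdot,\omega+K)/t-1)_+)$. For $x\in\omega$ and $y\in x+K$ we have $\varphi(y)=0$ and $\int_{B(x,4)}\varphi\le C\psi(y)$. Sum Lemma \ref{l:shell} over the points $x$ within distance $2$ of $U$:
\[
\int_{(\omega+K)^{2t}}\varphi^2\le Ct^3\sum_x\int_{x+K}(\psi-\varphi)^2\le Ct^3m\|\psi-\varphi\|^2.
\]
By \eqref{ims} and \eqref{small} we have, in all cases,
\begin{equation}\label{step2}
\|f\|^2\ge\tfrac12,\qquad q(f)\le E\|f\|^2(1+C|s|mn^{-\sigma/2}),\qquad p(f)\le Cn^{-\sigma/2}E.
\end{equation}
In case (I), $f$ vanishes near $\omega+e^{-s}K$. In case (II), $e^{-s}K=K$. Thus $g(y)=e^{-ds/2}f(e^{-s}y)$ lies in the form domain of $e^sU$ for the configuration $e^s\omega$. It satisfies $\|g\|=\|f\|$ and $\|\nabla g\|^2=e^{-2s}\|\nabla f\|^2$.

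\textit{Step 3: potential energy.} Let $p'$ be the potential energy of $g$ in $e^s\omega$. In case (II), $p'=e^{-s}p(f)$. In case (I),
\[
p'=e^{-ds}\sum_{x\in\omega}\int w(y)f(x+e^{-s}y)^2dy.
\]
Integration of the gradient along rays gives
\[
\int_{|y|<1}|f(x+e^{-s}y)-f(x+y)|^2dy\le Cs^2\int_{B(x,2)}|\nabla f|^2.
\]
By Minkowski's inequality and regularity, $(e^{ds}p')^{1/2}\le p(f)^{1/2}+C|s|(m\,q(f))^{1/2}$. In both cases \eqref{step2} therefore gives $p'\le e^{-2s}p(f)+C|s|mn^{-\sigma/4}E$. The Rayleigh quotient of $g$ is at most $e^{-2s}E(1+C|s|mn^{-\sigma/4})$, which proves the claim.
\end{proof}

\pt{4.2} Let $D$ be the centred cube of side $\ell=Rn^{\sigma/(2d)}$, so that $|D|=n^{1+\sigma/2}$. Put
\[
G(E)=\PP\{E_1(D)\le E\},\qquad E[x]=Ee^{2x/(dn)},\qquad r=R\ln^2n.
\]
An energy $E=E(n)$ is called \textit{admissible} if $E=(1+O(n^{-\sigma}))\bE$. By Proposition \ref{p:lif}, an admissible energy has $\ln G(E)=-n+O(n^{1-\sigma})$. Conversely, any quantile of $G$ at a level $n^{O(1)}e^{-n}$ is admissible.

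\begin{lemma}\label{l:vol}
Let $E$ be admissible. For any bounded set $A$,
\begin{equation}\label{meet}
\PP\{\text{some cube }Q\text{ of side }3r\text{ meeting }A\text{ has }E_1(Q)\le E\}\le C\frac{|A^r|}{|D|}G(E).
\end{equation}
For any cube $U$ of side at most $n^4$,
\begin{equation}\label{comp}
\PP\{E_1(U)\le E\}\le\Big(1+o(1)+C\frac{|(U\setminus D)^r|}{|D|}\Big)G(E+n^{-10}).
\end{equation}
\end{lemma}
\begin{proof}
Let $g$ be the probability that a given cube of side $10r$ has $E_1\le E$. The cube $D$ contains $k\ge c|D|/r^d$ such cubes at mutual distances greater than $2$. Thus $1-(1-g)^k\le G(E)\le1/2$, so $kg\le2G(E)$. There is a fixed family of at most $C|A^r|/r^d$ cubes of side $10r$ such that every $Q$ in \eqref{meet} lies in one of them. This proves \eqref{meet}.

By \eqref{well}, outside an event of probability at most $e^{-3n/2}=o(G(E))$, the wells contributing to $Z(U)$ are within $2r_0$ of each other. In that case, if $E_1(U)\le E$, Lemma \ref{l:agmon} with $t=r$ gives a cube $Q$ of side $3r$ with $E_1(Q\cap U)\le E+n^{-10}$. Either $Q\cap U\subset D$, or $Q$ meets $U\setminus D$. Now \eqref{comp} follows from \eqref{meet}.
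\end{proof}

\begin{proposition}\label{p:slope}
For admissible $E$ and fixed $x\in\RR$, $\ \lim_{n\to\infty}G(E[x])/G(E)=e^x$.
\end{proposition}
\begin{proof}
Let $A=\{E_1(D)\le E\}$, let $M$ be the number of points in the doubled cube $2D$, and put $\bar M=\nu|2D|$. For configurations in $2D$,
\begin{equation}\label{rn}
d\PP_{\nu e^t}/d\PP_\nu=\exp\big(tM-\bar M(e^t-1)\big).
\end{equation}
Proposition \ref{p:lif} at the intensities $\nu e^t$ and $\nu$ gives, for $|t|\le1/2$,
\[
\ln\EE(e^{tM}\mid A)=(\bar M-n)(e^t-1)+O(n^{1-\sigma}).
\]
For $t=\pm n^{-3\sigma/4}$ the right side is $t(\bar M-n)+O(n^{1-\sigma})$. By Markov's inequality,
\[
\PP\{|M-\bar M+n|>n^{1-\sigma/8}\mid A\}\le2\exp(-n^{1-7\sigma/8}+Cn^{1-\sigma})\to0.
\]
Thus, given $A$, about $n$ points are missing. Let $A'$ be the part of $A$ on which $D$ is regular and $|M-\bar M+n|\le n^{1-\sigma/8}$. It depends only on the points in $2D$, and $\PP(A')=(1-o(1))G(E)$ by \eqref{irreg}.

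Take $s=-x/(dn)$. For $t=ds=-x/n$, the density \eqref{rn} equals $e^{x+o(1)}$ uniformly on $A'$, because $t^2\bar M\to0$. If $\omega$ has intensity $\nu e^{ds}$, then $e^s\omega$ has intensity $\nu$. Hence Proposition \ref{p:dil} gives
\[
\PP\{E_1(e^sD)\le E[x+o(1)]\}\ge\PP_{\nu e^{ds}}(A')=e^{x+o(1)}G(E).
\]
Since $|(e^sD\setminus D)^r|\le Cr\ell^{d-1}=o(|D|)$ and $n^{-10}=o(\bE/n)$, inequality \eqref{comp} bounds the left side by $(1+o(1))G(E[x'])$ for any fixed $x'>x$. Letting $x\uparrow x'$ we get $\liminf G(E[x'])/G(E)\ge e^{x'}$, for every real $x'$ and every admissible $E$. Applied to the energy $E[x']$ and the shift $-x'$, this is the matching upper bound.
\end{proof}

\pt{4.3} Proposition \ref{p:dil} has no additive error, so it also controls arbitrarily short energy intervals. This gives a Wegner-type estimate which keeps the Lifshitz factor. For an interval $I$ let
\[
A_z(I)=\{E_1(B_z)\in I,\ E_1(B_z')\in I,\ B_z'\text{ is regular}\}.
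\]

\begin{proposition}\label{p:weg}
If $E$ is admissible and $I\subset(-\infty,E]$, then
\[
\PP(A_z(I))\le Cn^{4d+2}\,|I|\ \PP\{E_1(B_z)\le E\}.
\]
\end{proposition}
\begin{proof}
The position of the grid of $b$-cells plays no role in Proposition \ref{p:dil}, so we may take $z$ as the origin. Write $A=A_z(I)$ and $s_0=n^{-4d}$. Suppose that $-s_0\le s\le s'\le0$ and $e^s\omega\in A$. Since $e^{s'-s}B_z'\subset B_z$, Proposition \ref{p:dil} gives
\[
E_1^{e^{s'}\omega}(B_z)\le e^{-(s'-s)}E_1^{e^s\omega}(B_z')\le E_1^{e^s\omega}(B'_z)-(s'-s)\bE/4.
\]
With $s'=0$ this shows that $E_1^\omega(B_z)\le E$. If also $e^{s'}\omega\in A$, it shows that $s'-s\le4|I|/\bE$. Hence
\[
\int_{-s_0}^0\PP\{e^s\omega\in A\}\,ds\le\frac{4|I|}{\bE}\,\PP\{E_1(B_z)\le E\}.
\]
For these $s$, the set $e^s\omega$ is distributed as the union of $\omega$ and an independent Poisson set of intensity at most $Cs_0$. The latter misses $2B_z$ with probability at least $c$. So the integrand is at least $c\,\PP(A)$. Finally, $1/\bE\le Cn^2$.
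\end{proof}

\section{Statistics of the Lowest Levels}

\textbf{5.1} Let $\Gamma_1<\Gamma_2<\dots$ be the points of a unit-rate Poisson process on $(0,\infty)$. The points $\ln\Gamma_j$ form a Poisson process of intensity $e^xdx$ on $\RR$.

\begin{theorem}\label{th:poisson}
There are nonrandom energies $e_L\sim\kappa(\nu/\ln|\Lambda_L|)^{2/d}$ such that, for each $J$, as $L\to\infty$,
\[
\Big(\frac d2\,\ln|\Lambda_L|\ \frac{E_j(\Lambda_L)-e_L}{e_L}\Big)_{j\le J}\longrightarrow(\ln\Gamma_j)_{j\le J}\quad\text{in distribution}.
\]
In particular, \eqref{gaplaw} holds.
\end{theorem}
\begin{proof}
Put $\Lambda=\Lambda_L$, $n=\ln|\Lambda|$ and $e_L=\inf\{E:G(E)\ge|D|/|\Lambda|\}$. This energy is admissible, and $G(e_L[-y])<|D|/|\Lambda|\le G(e_L)$ for $y>0$. Proposition \ref{p:slope} therefore gives
\[
G(e_L[x])\,|\Lambda|/|D|\to e^x,\qquad x\in\RR.
\]
Let $D_i$ be the translates of $D$ by $(\ell+3)\mathbb Z^d$ contained in $\Lambda$. There are $(1+o(1))|\Lambda|/|D|$ of them, and the variables $E_1(D_i)$ are independent with distribution function $G$. By the Poisson limit theorem, their order statistics $X_1\le X_2\le\dots$ obey the asserted limit law. Also $E_j(\Lambda)\le X_j$. It remains to show that $X_j\le E_j(\Lambda)+n^{-10}$ for $j\le J$, with probability tending to one.

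Fix $x$ and put $E=e_L[x]$. Work on $\Omega_n\cap\{X_J\le E\}$, whose limiting probability is close to one if $x$ is large. Let $Q_z$ be the cube of side $3r$ centred at $z\in\cZ$. As in \eqref{red}, but with $t=r$, there are $j$ points $z\in\cZ$ such that $E_1(Q_z\cap\Lambda)\le E_j(\Lambda)+n^{-10}$.

The set $A=\Lambda\setminus\bigcup_iD_i$ has $|A^r|=o(|\Lambda|)$. By \eqref{meet} at the energy $E+n^{-10}$, outside an event of probability $o(1)$ none of these $Q_z$ meets $A$. Each $Q_z\cap\Lambda$ then lies in one $D_i$. Different $z$ give different $i$, because they are at least $n^5$ apart. This is the required bound on $X_j$.

Formula \eqref{gaplaw} follows since $\Gamma_1/\Gamma_2$ is uniform on $(0,1)$.
\end{proof}

\pt{5.2} For an almost sure bound we treat together all boxes whose volumes lie between $e^n$ and $e^{n+1}$. As the box grows, a local level moves only while the boundary passes through its cube $B_z$. We show that two competing levels do not move at the same time, and apply Proposition \ref{p:weg} to the one at rest.

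\begin{theorem}\label{th:gap}
Let $\theta\ge0$ and $L_{k+1}-L_k\ge cL_k^{-\theta}$ for all $k$. There is a constant $C$ such that almost surely, for all large $k$,
\[
E_2(\Lambda_{L_k})-E_1(\Lambda_{L_k})\ge L_k^{-\theta}(\ln L_k)^{-C}.
\]
\end{theorem}
\begin{proof}
Let $n$ be an integer. Consider the boxes $\Lambda=\Lambda_{L_k}$ with $n\le\ln|\Lambda|<n+1$. Let $\LL_n$ be the set of $z\in\LL$ for which $B_z$ meets $\Lambda(n+1)$. It has at most $e^n$ elements. Put
\[
t_n=\inf\{E:G(E)\ge n|D|e^{-n}\},\qquad t_n'=t_n[1].
\]
These energies are admissible. Call $z$ \textit{deep} if $E_1(B_z)\le t_n'$. By \eqref{comp} and Proposition \ref{p:slope}, this event has probability $\pi_n\le n^Ce^{-n}$.

Almost surely, the following hold for all large $n$.
\begin{itemize}
\item[(a)] $\Omega_n$ occurs, and $\LL_n$ contains at most $e^{2\eta n}$ wells.
\item[(b)] $E_2(\Lambda(n))\le t_n$.
\item[(c)] $B_z$ is regular for every deep $z\in\LL_n$.
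\item[(d)] No two deep $z,z'\in\LL_n$ satisfy both $|z-z'|_\infty\ge n^5$ and $\big||z|_\infty-|z'|_\infty\big|\le n^4$.
\end{itemize}
Indeed, the probabilities of failure are summable. For (a), use \eqref{omega}, \eqref{well} and Markov's inequality. For (b), the cube $\Lambda(n)$ contains at least $e^n/(2|D|)$ independent copies of $D$, and fewer than two of them have $E_1\le t_n$ with probability at most $e^{-cn}$. For (c), sum \eqref{irreg} over $\LL_n$. For (d), independence gives the bound $Cn^4e^{2n-n/d}\pi_n^2$.

Let $\epsilon=e^{-\theta n/d}n^{-C_1}$, with $C_1$ to be chosen. Suppose that (a)--(d) hold and that $E_2(\Lambda)-E_1(\Lambda)\le\epsilon$ for one of our boxes. By (b) and \eqref{red}, there are distinct $z,z'\in\cZ\cap\LL_n$ such that $E_1(B_z\cap\Lambda)$ and $E_1(B_{z'}\cap\Lambda)$ are at most $t_n+e^{-n^{3/2}}$ and differ by at most $2\epsilon$. Both points are deep. By (d), their cubes cannot both meet $\partial\Lambda$, so we may assume $B_z\subset\Lambda$. Put
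\[
V=B_{z'}\cap\Lambda,\qquad I_V=[E_1(V)-3\epsilon,E_1(V)+3\epsilon]\cap(-\infty,t_n'].
\]
By (c) and \eqref{half}, the event
\begin{equation}\label{bad}
\{E_1(V)\le t_n'\}\cap A_z(I_V)
\end{equation}
occurs.

Now fix nonrandom $z,z',V$ with $|z-z'|_\infty\ge n^5$, and condition on the points near $B_{z'}$. Proposition \ref{p:weg} bounds the probability of \eqref{bad} by $Cn^{4d+2}\epsilon\pi_n^2$. The set $B_{z'}\cap\Lambda_L$ changes only while $L$ crosses an interval of length at most $2n^4$. So for each $z'$ there are at most $Cn^4e^{\theta n/d}$ possible sets $V$. The union of all events \eqref{bad} has probability at most
\[
Ce^{2n}\cdot n^4e^{\theta n/d}\cdot n^{4d+2}\epsilon\pi_n^2\le n^{C-C_1}.
\]
This is summable for large $C_1$, and the Borel-Cantelli lemma completes the proof.
\end{proof}

\section{Bose-Einstein Condensation and Long-Range Order}

\textbf{6.1} Write $\Lambda=\Lambda_L$ and $E_j=E_j(\Lambda)$, with normalized eigenfunctions $\varphi_j$ and $\varphi_1\ge0$. Almost surely the measures $|\Lambda|^{-1}\sum_j\delta_{E_j}$ converge vaguely to a nonrandom \textit{density of states} $d\mathcal N$ \cite{PF}. For all our impurities this is a case of the superadditive ergodic theorem \cite{AK}, since Dirichlet counting functions are superadditive and obey \eqref{weyl}.

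In the grand canonical ensemble at inverse temperature $\beta>0$ and density $\rho>0$, the occupation numbers $N_j$ and the chemical potential $\mu_L<E_1$ are defined by
\[
N_j=\frac1{e^{\beta(E_j-\mu_L)}-1},\qquad\sum_jN_j=\rho|\Lambda|.
\]
For $-\infty\le\mu\le0$ put
\[
\rho(\mu)=\int\frac{d\mathcal N(E)}{e^{\beta(E-\mu)}-1},\qquad\rho_c=\rho(0),\qquad\rho_0=(\rho-\rho_c)_+.
\]

\begin{lemma}\label{l:ui}
Almost surely $\lim_{\epsilon\downarrow0}\limsup_{L\to\infty}|\Lambda|^{-1}\sum_{E_j\le\epsilon}E_j^{-1}=0$. In particular, $\rho_c<\infty$.
\end{lemma}
\begin{proof}
For small $E$ use cells of side $b_E=cE^{-1/(d+2)}\ge1$. Let $f$ be a combination of eigenfunctions with $E_j\le E$, having zero mean on each empty cell that meets $\Lambda$. Lemma \ref{l:empty} and the Poincar\'e inequality give $\|f\|^2\le Cb_E^{d+2}E\|f\|^2$, so $f=0$ if $c$ is small. Thus $\#\{j:E_j\le E\}$ is at most the number of these cells.

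Let $\xi(y)$ be the supremum of the sides of cubes that contain $y$ and no point of $\omega$. This stationary field has finite moments of all orders. Each of the above cells has volume at least $1$ inside $\Lambda_{L+2}$, so $\#\{j:E_j\le E\}\le|\{y\in\Lambda_{L+2}:\xi(y)\ge b_E\}|$. Therefore
\[
\sum_{E_j\le\epsilon}\frac1{E_j}=\int_0^\infty\#\{j:E_j\le\min(E,\epsilon)\}\frac{dE}{E^2}\le C\int_{\Lambda_{L+2}}\xi^{d+2}\,\mathbb I_{\{\xi\ge b_\epsilon\}}.
\]
Apply the ergodic theorem and let $\epsilon\downarrow0$.
\end{proof}

\begin{theorem}[Kac-Luttinger conjecture]\label{th:bec}
Let $d\ge1$, let $\nu,\beta,\rho>0$, and let $u$ be of kind {\rm(I)} or {\rm(II)}. Suppose that $L_{k+1}-L_k\ge cL_k^{-\theta}$ for some $0\le\theta<d$. Then almost surely, along $\Lambda=\Lambda_{L_k}$,
\begin{equation}\label{bec}
\lim_{k\to\infty}\frac{N_1}{|\Lambda|}=\rho_0,\qquad\lim_{\epsilon\downarrow0}\limsup_{k\to\infty}\frac1{|\Lambda|}\sum_{j\ge2,\ E_j\le\epsilon}N_j=0.
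\end{equation}
In particular, $\max_{j\ge2}N_j/|\Lambda|\to0$. Moreover $\|\varphi_1-\Psi_k\|\to0$, where $\Psi_k$ is the normalized Dirichlet ground state of $-\Delta$ in a random ball of volume $\nu^{-1}\ln|\Lambda|$.
\end{theorem}

The usual thermodynamic limit $L_N=(N/\rho)^{1/d}$ is the case $\theta=d-1$.
\medskip

\begin{proof}
Choose $\eta$ in Section 3 so that $2\eta<1-\theta/d$, and put $n=\lfloor\ln|\Lambda|\rfloor$. We use (a)--(c) from the proof of Theorem \ref{th:gap}. For $j\ge2$ we have $N_j\le1/(\beta(E_j-E_1))$.

By (a) and \eqref{red}, at most $e^{2\eta n}$ eigenvalues satisfy $E_j\le(1+\gamma)\bE$. By Theorem \ref{th:gap}, those with $j\ge2$ hold at most $n^Ce^{(2\eta+\theta/d)n}=o(|\Lambda|)$ particles. The remaining eigenvalues satisfy $E_j-E_1\ge cE_j$, because $E_1\le t_n=(1+o(1))\bE$. So Lemma \ref{l:ui} gives the second limit in \eqref{bec}. Since $E_2\to0$, it also gives $N_2/|\Lambda|\to0$.

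Consider a subsequence along which $\mu_L\to\mu\in[-\infty,0]$. The limit just proved, the vague convergence and \eqref{weyl} give
\begin{equation}\label{exc}
|\Lambda|^{-1}\sum_{j\ge2}N_j\to\rho(\mu).
\end{equation}
If $\mu<0$, then $N_1/|\Lambda|\to0$ and $\rho=\rho(\mu)<\rho_c$. If $\mu=0$, then $N_1/|\Lambda|\to\rho-\rho_c\ge0$. This proves the first limit in \eqref{bec}. It also shows that $\mu_L\to0$ when $\rho\ge\rho_c$.

Let $z\in\cZ$ realize $Y_1(\Lambda)$, and let $\varphi\ge0$ be the normalized ground state in $B_z\cap\Lambda$. By \eqref{red} and Theorem \ref{th:gap},
\[
1-\langle\varphi,\varphi_1\rangle^2\le e^{-n^{3/2}}/(E_2-E_1)\to0.
\]
The functions $f_k(y)=R^{d/2}\varphi(z+Ry)$ satisfy $\|\nabla f_k\|^2\le\kappa\nu^{2/d}+o(1)$. By Lemma \ref{l:agmon} they decay exponentially in $L^2$, uniformly in $k$. Hence they are precompact in $L^2(\RR^d)$. By (c) and \eqref{leak}, $|\{f_k>\tau\}|\le1/\nu+o(1)$ for each $\tau>0$.

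So every limit point $f\ge0$ has $\|f\|=1$, $|\{f>0\}|\le1/\nu$ and $\|\nabla f\|^2\le\kappa\nu^{2/d}$. This is the case of equality in the Faber-Krahn inequality, which forces $f$ to be the ground state of a ball of volume $1/\nu$ (see \cite{BZ}). Undoing the scaling proves the last assertion.
\end{proof}

Every sequence $L\to\infty$ has a subsequence with spacing at least $1$. Hence $N_1/|\Lambda|\to\rho_0$ and $N_2/|\Lambda|\to0$ \textit{in probability}, with no condition on the sides.

\pt{6.2} Following \cite{LPZ,LZ}, define the \textit{space-averaged} one-body reduced density matrix
\[
\tilde\rho_L(x)=\frac1{|\Lambda|}\sum_jN_j\int\varphi_j(y)\varphi_j(y+x)\,dy.
\]
The identification of the ODLRO in \cite{LZ} extends to all our models.

\begin{corollary}
In the setting of Theorem \ref{th:bec}, let $\rho\ge\rho_c$. Then almost surely
\[
\lim_{|x|\to\infty}\limsup_{k\to\infty}|\tilde\rho_{L_k}(x)-\rho_0|=0.
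\]
\end{corollary}
\begin{proof}
Write $N_j=\sum_{i=1}^Je^{-i\beta(E_j-\mu_L)}+e^{-J\beta(E_j-\mu_L)}N_j$. The first part is controlled by the free heat kernel, which dominates the kernel with impurities. In the second part the term $j=1$ contributes $\rho_0+o(1)$, since $E_1,\mu_L\to0$ and $\|\varphi_1-\varphi_1(\cdot+x)\|^2\le|x|^2E_1$. The terms $j\ge2$ are treated as in \eqref{exc}. Hence
\[
\limsup_{k\to\infty}|\tilde\rho_{L_k}(x)-\rho_0|\le\sum_{i=1}^J\frac{e^{-|x|^2/(4i\beta)}}{(4\pi i\beta)^{d/2}}+\int\frac{e^{-J\beta E}}{e^{\beta E}-1}\,d\mathcal N(E).
\]
Let $|x|\to\infty$ and then $J\to\infty$.
\end{proof}

\section{Comments and discussion}

\textbf{7.1 The spacing condition is sharp}
\smallskip

\noindent As the box grows, the ground state must jump from one well to another infinitely often. A dense sequence of sides detects these jumps. The next theorem shows that Theorem \ref{th:gap} is optimal up to the power of the logarithm, and that Theorem \ref{th:bec} does not extend to $\theta=d$.

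\begin{theorem}\label{th:sharp}
Let $\theta>0$, $L_k\uparrow\infty$ and $L_{k+1}-L_k\le CL_k^{-\theta}$. Then almost surely
\[
\liminf_{k\to\infty}L_k^\theta\big(E_2(\Lambda_{L_k})-E_1(\Lambda_{L_k})\big)=0.
\]
If $\theta\ge d$ and $\rho>\rho_c$, then almost surely $\limsup_kN_2/N_1=1$, and \eqref{bec} fails.
\end{theorem}
\begin{proof}
We first claim that if $h>0$ is small and $E'=E_1(B_z\cap\Lambda_{L+h})\le1$, then
\begin{equation}\label{lip}
E_1(B_z\cap\Lambda_L)\le(1+Ch)E'.
\end{equation}
Let $\varphi\ge0$ be a normalized ground state for $E'$, and put $F=\partial\Lambda_{L+h}$. Cover $F$ by congruent small closed cubes lying outside $\Lambda_{L+h}$, with bounded overlap. Lemma \ref{l:shell} and the Poincar\'e inequality normal to the faces give
\[
\int_{F^h}\varphi^2\le Ch^3\int_{F^5}\varphi^2\le Ch^3E'.
\]
Now use \eqref{ims} with a cutoff that vanishes on $F^{h/2}$ and equals $1$ off $F^h$. This proves \eqref{lip}.

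Define $E_*$ by $\nu v(E_*)=21n/20$. Let $k_0$ be the first index with $|\Lambda_{L_k}|\ge e^n$, and $k_1$ the last with $|\Lambda_{L_k}|\le e^{11n/10}$. With probability tending to one, $\Omega_n$ occurs and
\[
E_1(\Lambda_{L_{k_0}})\le(1+\gamma)\bE,\qquad E_1(\Lambda_{L_{k_1}})\le E_*,\qquad\min_{z\in\LL_n}E_1(B_z)>E_*+e^{-n}.
\]
This follows from Proposition \ref{p:lif}, using independent copies of $D$ for the first two events and a union bound for the third. By Fatou's lemma, almost surely all this happens for infinitely many integers $n$.

For such $n$ and $k_0\le k\le k_1$, let $z_k\in\cZ$ realize $Y_1(\Lambda_{L_k})$. By \eqref{red}, $z_{k_0}\in\LL_n$ and $z_{k_1}\notin\LL_n$. So $z_k\ne z_{k+1}$ for some $k$. By \eqref{lip} and the monotonicity of $Y_1$,
\[
E_2(\Lambda_{L_k})\le Y_2(\Lambda_{L_k})\le E_1(B_{z_{k+1}}\cap\Lambda_{L_k})\le(1+CL_k^{-\theta})Y_1(\Lambda_{L_k}).
\]
By \eqref{red}, the gap at this index is at most $C\bE L_k^{-\theta}+2e^{-n^{3/2}}=o(L_k^{-\theta})$.

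Finally, $N_1\le\rho|\Lambda|$ implies $E_1-\mu_L\ge c/|\Lambda|$. For $\theta\ge d$ the gap is $o(1/|\Lambda|)$ along the indices just found, so $N_2/N_1\to1$ along them.
\end{proof}

\noindent\textbf{7.2 Canonical ensemble}
\smallskip

\noindent The condensation result also holds with exactly $N=\rho|\Lambda|$ particles. Let $\rho>\rho_c$ and fix a typical $\omega$. In the canonical state the excited occupation numbers are independent geometric variables with means $m_j=(e^{\beta(E_j-E_1)}-1)^{-1}$, conditioned on their sum being at most $N$. The proof of \eqref{exc} applies with $E_1$ in place of $\mu_L$. It gives $|\Lambda|^{-1}\sum_{j\ge2}m_j\to\rho_c$ and $m_2=o(|\Lambda|)$. The unconditioned sum has variance at most $(1+m_2)\sum_{j\ge2}m_j=o(|\Lambda|^2)$. Hence the conditioning event has probability tending to one, and the mean density in the ground state tends to $\rho-\rho_c$.

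\medskip
\noindent\textbf{7.3 Scope}
\smallskip

\noindent The centring $e_L$ in Theorem \ref{th:poisson} is defined as a quantile. We identify it only up to a relative error $O((\ln L)^{-\sigma})$, which is larger than the fluctuations. The gap law \eqref{gaplaw} does not involve it. Impurities of infinite range and interactions between the bosons are not covered.

\end{document}
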